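# A curvature characterization of Hörmander's $L^2$-estimate for singular Hermitian vector bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hosono and Inayama showed that a Hölder continuous weight is plurisubharmonic if all its multiples satisfy Hörmander's twisted estimate. We determine exactly which measurable Hermitian metrics, of any rank, satisfy the estimate. Under a mild nondegeneracy assumption, they are the Griffiths semipositive metrics whose pointwise curvature, which exists almost everywhere, is Nakano semipositive. Hence singular Nakano semipositivity, defined by $L^2$-estimates, is a local property, is preserved by tensor products, and coincides with the twisted Hörmander positivity of Hosono and Inayama.

## 1. Introduction

A *singular Hermitian metric* $h$ on a holomorphic vector bundle is a measurable metric that is finite and positive definite almost everywhere. We identify metrics that agree a.e. In a holomorphic frame we write $|u|_h^2=u^*hu$ and
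$$g=h^{-1}.$$
The metric is *Griffiths semipositive* if $g$ has an everywhere defined representative such that $\xi g\xi^*$ is plurisubharmonic (psh) for every local holomorphic row vector $\xi$. We then always use this representative, which is locally bounded.

For a metric on $\Omega\times\mathbb C^r$, where $\Omega\subset\mathbb C^n$ is a domain, consider the following condition.

**(H)** For every smooth strictly psh $\psi$ on $\Omega$ and every smooth, compactly supported, $\bar\partial$-closed $\mathbb C^r$-valued $(0,1)$-form $\alpha$, there is a smooth $u$ with $\bar\partial u=\alpha$ and
$$\int_\Omega|u|_h^2e^{-\psi}\le\int_\Omega|\alpha|^2_{h,\,i\partial\bar\partial\psi}\,e^{-\psi},$$
provided the right side is finite.

The *twisted Hörmander condition* of [HI] is (H) for all tensor powers $h^{\otimes m}$.

### Previous results

Extending a one-dimensional result of Berndtsson [Be], Hosono and Inayama [HI, Theorems 1.3 and 3.5] proved that the twisted Hörmander condition implies plurisubharmonicity, or Griffiths semipositivity in higher rank, under Hölder continuity. They asked whether their condition is equivalent to Nakano positivity. The best later results known to us are these.

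* Deng, Ning and Wang [DNW] treated continuous weights using all $m$, and $C^2$ weights using only $m=1$. Deng, Ning, Wang and Zhou [DNWZ] proved that for **$C^2$ metrics** the estimate with $m=1$ characterizes Nakano semipositivity.
* For **singular metrics**, the estimate implies *Griffiths* semipositivity. Liu proved this for continuous metrics [L1], and then under semicontinuity assumptions [L2]; see also Liu and Zhang [LZ]. Matsumura [M] proved it from estimates for $(n,n)$-forms, assuming only $g\in L^1_{\rm loc}$.
* In the other direction, $L^2$-estimates are known for singular metrics that are assumed to have suitable smooth approximations [dC, GMY, IM], and for $h\otimes\det h$ with $h$ Griffiths semipositive [I].

When $n,r\ge2$, Griffiths semipositivity does not imply (H), so these converses are not characterizations. Moreover, the curvature current of a singular metric need not be a measure [R]. Singular Nakano semipositivity has therefore been *defined* by the estimates. Inayama [I] gave a local and a global definition and asked whether they agree.

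### New results

In §2 we observe that if $h$ is Griffiths semipositive, then $g$ has a second order Taylor expansion in the mean at almost every point $x$. So $h$ has a Chern curvature tensor $\Theta_h(x)$ for a.e. $x$. Consider the condition

**(N)** $h$ is Griffiths semipositive, and $\Theta_h(x)$ is Nakano semipositive for almost every $x$.

**Theorem A (converse).** *Let $h$ be a singular Hermitian metric on $\Omega\times\mathbb C^r$, where $\Omega\subset\mathbb C^n$ is any domain. Assume that $g\in L^1_{\rm loc}(\Omega)$ and that $h$ is integrable on some nonempty open set. Then (H) implies (N).*

No semicontinuity is assumed, and only $m=1$ and smooth compactly supported data are used. The next theorem shows that on pseudoconvex domains the conclusion is also sufficient. For a real $(1,1)$-form $\theta$, write $B_\theta=[\theta\wedge\cdot\,,\Lambda_\omega]$.

**Theorem B (existence).** *Let $X$ be an $n$-dimensional complex manifold admitting a complete Kähler metric. Let $\omega$ be any Kähler form and $\theta$ a continuous positive definite $(1,1)$-form on $X$. Let $h$ be a Griffiths semipositive singular metric on $E\to X$ such that $i\Theta_h\ge\theta\otimes\mathrm{Id}$ in the sense of Nakano almost everywhere. Let $q\geq1$, and let $f\in L^2_{n,q}(X,E;\omega,h)$ be $\bar\partial$-closed. Then there is $u$ with $\bar\partial u=f$ and*
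$$\int_X|u|^2_{\omega,h}\,dV_\omega\le\int_X\langle B_\theta^{-1}f,f\rangle_{\omega,h}\,dV_\omega,$$
*provided the right side is finite.*

**Corollary C.** *Let $h$ be a singular Hermitian metric on a bundle over a complex manifold. Assume that $g\in L^1_{\rm loc}$ and that $h$ is locally integrable on a dense open set. (Both hold if $h$ is Griffiths semipositive.) The following are equivalent.*

1. *$h$ satisfies (N).*
2. *Every point has a coordinate neighbourhood on which $h$ satisfies (H).*
3. *Every point has a coordinate neighbourhood on which all $h^{\otimes m}$ satisfy (H).*
4. *On every Stein open set, for every Kähler form, every smooth strictly psh $\psi$ and every $q\ge1$, the conclusion of Theorem B holds for $he^{-\psi}$ and $\theta=i\partial\bar\partial\psi$.*

*This class of metrics is closed under tensor products.*

This answers the closing question of [HI] for singular metrics. It also shows that the local and global definitions in [I] agree.

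**Theorem D.** *A continuous positive definite metric satisfies the conditions of Corollary C if and only if it is locally an increasing uniform limit of smooth Nakano positive metrics.*

**The rank one case.** Let $\phi$ be measurable and finite a.e., with $e^\phi\in L^1_{\rm loc}$, and suppose $e^{-\phi}$ satisfies (H). By Theorem A, either $\phi$ is a.e. equal to a psh function, or $e^{-\phi}$ is integrable on no open set. In the second case (H) is vacuous, since $\alpha=0$ is the only admissible datum. This case occurs even for upper semicontinuous $\phi\in L^1_{\rm loc}$: take $\phi=-\sum2^{-k}|z-a_k|^{-1/2}$ with $(a_k)$ dense. So the integrability assumption on $h$ in Theorem A cannot be dropped.

### Method and credit

Convolution of $g$ does not preserve Nakano semipositivity (see [LZ, §4]). The main new step, in §4, repairs the loss by a uniformly small scalar weight, outside a pluripotentially small set. In §5 we move that set far away by changing the Kähler metric. In §6 we globalize without loss in the constant.

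The Gaussian test in §3 comes from [DNW, DNWZ]. Step 2 of §3 adapts the restriction and convolution method of [L2, LZ]. Solving $\bar\partial$ with an error term follows Demailly [D82]. The quadratic form in §6 is that of Siu's $\partial\bar\partial$-Bochner–Kodaira technique [S].

## 2. The curvature of a Griffiths semipositive metric

### Notation

Subscripts $j,\bar k$ on functions denote $\partial/\partial z_j,\partial/\partial\bar z_k$, and $Lw=(w_{j\bar k})$. For an array $Y=(Y_{j\bar k})$ of $r\times r$ matrices with $Y_{j\bar k}^*=Y_{k\bar j}$, write

* $Y\ge_N0$ if $\sum v_k^*Y_{j\bar k}v_j\ge0$ for all $v_1,\dots,v_n\in\mathbb C^r$;
* $Y\ge_G0$ if $\sum a_j\bar a_kY_{j\bar k}\ge0$ for all $a\in\mathbb C^n$.

For a smooth positive definite matrix function $P$, put
$$R_{j\bar k}(P)=P_{j\bar k}-P_jP^{-1}P_{\bar k}.$$
The metric $P^{-1}$ has curvature $\Theta_{j\bar k}=R_{j\bar k}(P)P^{-1}$. It is therefore Nakano semipositive exactly when $R(P)\ge_N0$. Direct computation gives
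$$R(e^wP)=e^w\big(R(P)+Lw\otimes P\big),\qquad \operatorname{tr}\big(P^{-1}R(P)\big)=L\log\det P,\tag{2.1}$$
and, for a holomorphic row vector $\xi$,
$$(\xi P\xi^*)_{1\bar1}=(\xi_1+\xi P_1P^{-1})P(\xi_1+\xi P_1P^{-1})^*+\xi R_{1\bar1}(P)\xi^*.\tag{2.2}$$
Thus $R(P)\ge_G0$ exactly when all $\xi P\xi^*$ are psh. The Demailly–Skoda lemma [D, VII.8.2] states that
$$Y\ge_G0\ \Longrightarrow\ Y+\operatorname{tr}(P^{-1}Y)\otimes P\ge_N0.\tag{2.3}$$

A subscript $\varepsilon$ denotes convolution with a radial mollifier $\rho_\varepsilon\ge0$ supported in the $\varepsilon$-ball.

For the rest of this section $h$ is Griffiths semipositive on an open subset of $\mathbb C^n$. As in [BP], the functions $\xi g_\varepsilon\xi^*$ are psh, so $R(g_\varepsilon)\ge_G0$, and $g_\varepsilon\downarrow g$ at every point. Hence the psh functions $\ell^\varepsilon=\log\det g_\varepsilon$ decrease to the psh function
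$$\phi=\log\det g.$$
The entries of $g$ are linear combinations of locally bounded psh functions. So $g\in W^{1,2}_{\rm loc}$, and $\mu=(g_{j\bar k})$ is a measure with $\mu\ge_G0$. Write its Lebesgue decomposition as $\mu=\mu^{a}\,dV+\mu^s$.

### Pointwise curvature

A function whose Laplacian is a measure has, for some $p_0>1$ depending only on the dimension, a second order $L^{p_0}$-Taylor expansion at almost every point ([ABC, §4], going back to [CZ]). Thus for a.e. $x$ there is a Hermitian matrix polynomial $P^x$ of degree at most two with
$$\Big(s^{-2n}\int_{B(x,s)}|g-P^x|^{p_0}\Big)^{1/p_0}=o(s^2),\qquad P^x(x)=g(x)>0.\tag{2.4}$$
We define $\Theta_h(x)$ as the curvature of $(P^x)^{-1}$ at $x$. Expansions (2.4) transform like ordinary 2-jets, so this tensor does not depend on the frame or the coordinates.

By (2.4), the derivatives of $g_\varepsilon$ of order at most two at $x$ converge to those of $P^x$. Lebesgue's differentiation theorem then gives
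$$R(P^x)(x)=\mu^a(x)-\Gamma(x)\quad\text{a.e.},\qquad \Gamma_{j\bar k}:=g_jg^{-1}g_{\bar k}.\tag{2.5}$$

**Lemma 2.1.** *We have $\Gamma\in L^1_{\rm loc}$. If $h$ satisfies (N), then the measure $\mathcal R=\mu-\Gamma\,dV$ satisfies $\mathcal R\ge_N0$.*

*Proof.* Since $R(g_\varepsilon)\ge_G0$,
$$0\le(g_\varepsilon)_jg_\varepsilon^{-1}(g_\varepsilon)_{\bar j}\le(g_\varepsilon)_{j\bar j}.$$
Fatou's lemma gives $\Gamma_{j\bar j}\in L^1_{\rm loc}$, and Cauchy–Schwarz handles the other entries.

By (2.5) it remains to show $\mu^s\ge_N0$. We use the theorem of De Philippis and Rindler [DR, Theorem 1.1]. It says that if a vector-valued measure $\mu$ solves a homogeneous linear system $\mathcal A\mu=0$ with constant coefficients, then at $|\mu^s|$-a.e. point the polar $M=d\mu/d|\mu|$ lies in the kernel of the symbol of $\mathcal A$ at some nonzero real covector.

Here $\partial_l\mu_{j\bar k}=\partial_j\mu_{l\bar k}$ and $\partial_{\bar l}\mu_{j\bar k}=\partial_{\bar k}\mu_{j\bar l}$. So at $|\mu^s|$-a.e. point there is $a\in\mathbb C^n\setminus\{0\}$ with
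$$a_lM_{j\bar k}=a_jM_{l\bar k},\qquad \bar a_lM_{j\bar k}=\bar a_kM_{j\bar l}.$$
Hence $M_{j\bar k}=a_j\bar a_kM_0$ for a single matrix $M_0$, and $M_0\ge0$ because $\mu\ge_G0$. Therefore
$$\sum v_k^*M_{j\bar k}v_j=\Big(\sum a_kv_k\Big)^*M_0\Big(\sum a_jv_j\Big)\ge0.\qquad\square$$

**Lemma 2.2.** *Let $K>0$. Let $\kappa:\mathbb R\to\mathbb R$ be smooth, convex, nondecreasing and constant near $-\infty$, with $\kappa(s)=s$ for $s\ge-K-2$. Then $\Phi=\kappa(\phi)$ is a locally bounded psh function, and $L\Phi=\operatorname{tr}(g^{-1}\mathcal R)$ as measures on the Borel set $\{\phi>-K-2\}$.*

*Proof.* The first assertion is clear. We have $\Phi=F(g)$ for a smooth function $F$ on Hermitian matrices, and
$$F(g_\varepsilon)_{j\bar k}=F'(g_\varepsilon)\cdot(\mu_{j\bar k})_\varepsilon+F''(g_\varepsilon)\big((g_\varepsilon)_j,(g_\varepsilon)_{\bar k}\big).$$
The last term converges in $L^1_{\rm loc}$ to $F''(g)(g_j,g_{\bar k})$.

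For a test function $\chi$, the functions $\chi F'(g_\varepsilon)$ are bounded in $W^{1,2}$ and converge boundedly at every point to $\chi F'(g)$. Also $\mu_\varepsilon\to\mu$ strongly in $W^{-1,2}_{\rm loc}$. Hence
$$\int\chi F'(g_\varepsilon)\cdot\mu_\varepsilon\,dV=\int\chi F'(g_\varepsilon)\cdot d\mu+o(1)\longrightarrow\int\chi F'(g)\cdot d\mu .$$
So $\Phi_{j\bar k}=F'(g)\cdot\mu_{j\bar k}+F''(g)(g_j,g_{\bar k})\,dV$. Where $\phi>-K-2$, the derivatives of $F$ at $g$ are those of $\log\det$, which gives the claim. $\square$

**Lemma 2.3.** *If $\phi(x)>-\infty$ and $1\le b<\infty$, then $s^{-2n}\int_{B(x,s)}|h|^b$ stays bounded as $s\to0$. In particular, $h$ is locally integrable on an open set of full measure.*

*Proof.* Since $g$ is locally bounded, $|h|\le Ce^{-\phi}$ near $x$. By [Hö, Theorem 4.4.5], $\int_{|z|<1/2}e^{-u}\le C_n$ for every psh $u<1$ on the unit ball with $u(0)=0$. By upper semicontinuity this applies to $u(z)=b(\phi(x+2sz)-\phi(x))$ for small $s$. $\square$

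**Lemma 2.4.** *(a) If $\lambda$ is smooth and real, and $i\Theta_h\ge i\partial\bar\partial\lambda\otimes\mathrm{Id}$ a.e. in the sense of Nakano, then $he^\lambda$ satisfies (N).*

*(b) If $h$ and $h'$ satisfy (N), so does $h\otimes h'$.*

*Proof.* (a) By (2.1), only Griffiths semipositivity needs proof. Let $u=e^{-\lambda}\xi g\xi^*$. The measure $Lu$ has singular part $e^{-\lambda}\xi\mu^s\xi^*\ge0$. Its density at a.e. $x$ is $L(e^{-\lambda}\xi P^x\xi^*)(x)$, which is nonnegative by (2.1) and (2.2). Since $u$ is everywhere the limit of its ball averages, it is psh.

(b) The matrices $g_\varepsilon\otimes g'_\varepsilon$ have $R\ge_G0$ and decrease to $g\otimes g'$. So $h\otimes h'$ is Griffiths semipositive. Expansions (2.4) of bounded functions can be multiplied. Hence $\Theta_{h\otimes h'}=\Theta_h\otimes\mathrm{Id}+\mathrm{Id}\otimes\Theta_{h'}$ a.e., and both terms are Nakano semipositive. $\square$

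**Lemma 2.5.** *Let $U'\Subset U''$ be balls, with $h$ defined near $\overline{U''}$. There are an open set $O\subset U'$ and a psh function $p$ on $U''$ such that $g|_{U'\setminus O}$ is continuous, $-1\le p\le0$, $p=-1$ on $O$, and $\int_{U''}|p|$ is as small as we please.*

*Proof.* By the quasicontinuity theorem of [BT], we can choose $O$ with arbitrarily small capacity $\operatorname{Cap}(O,U'')$. Let $p$ be its relative extremal function. It has zero boundary values and $\int(dd^cp)^n=\operatorname{Cap}(O,U'')$ by [BT]. Finally $\int|p|^n\,dV\le C\int(dd^cp)^n$ by [Bł]. $\square$

## 3. Proof of Theorem A

Let $d\gamma_t=(t/\pi)^ne^{-t|z|^2}dV$.

**Lemma 3.1.** *Let $P$ be smooth and positive definite on a ball centred at $0$. Let $\chi$ be a real cutoff supported in this ball and equal to $1$ near $0$. Fix $e_1,\dots,e_n\in\mathbb C^r$, and put*
$$d_t=e^{t|z|^2}\sum_j\partial_j\big(\chi e^{-t|z|^2}P^{-1}e_j\big),\qquad I_t=\int\chi^2\sum_j|e_j|^2_{P^{-1}}\,d\gamma_t,$$
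$$\mathcal N=\sum_{j,k}(P^{-1}e_k)^*R_{j\bar k}(P)(P^{-1}e_j)\Big|_{z=0}.$$
*Then $\int|d_t|_P^2\,d\gamma_t=tI_t+\mathcal N+o(1)$ as $t\to\infty$.*

*Proof.* Take $\alpha=\chi\sum e_j\,d\bar z_j$, and form norms with $P^{-1}d\gamma_t$. Then $\bar\partial^*\alpha=-Pd_t$. With $\Theta$ the curvature of $P^{-1}$, the Bochner–Kodaira identity reads
$$\|\bar\partial^*\alpha\|^2+\|\bar\partial\alpha\|^2=\sum_{j,k}\|\partial_{\bar k}(\chi e_j)\|^2+t\|\alpha\|^2+\int\chi^2\sum_{j,k}\langle\Theta_{j\bar k}e_j,e_k\rangle_{P^{-1}}\,d\gamma_t .$$
The term $\|\bar\partial\alpha\|^2$ and the first sum on the right are exponentially small. The last term tends to $\mathcal N$. $\square$

Now let $h$ be as in Theorem A, and assume (H).

### Step 1. Holomorphic sections of locally finite norm

Suppose $h$ is integrable on $B(x,3s)\Subset\Omega$. Take a cutoff $\chi$ supported in this ball with $\chi=1$ on $B(x,2s)$, and let $e\in\mathbb C^r$. Apply (H) to $\bar\partial(\chi e)$ and $\psi=t|z-x|^2$. The solution $u_t$ is holomorphic on $B(x,s)$ and satisfies
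$$\int_{B(x,s)}|u_t|_h^2\le Ce^{-3ts^2}\qquad(t\ge1).$$
Since $|u_t|\le|g|^{1/2}|u_t|_h$ and $g\in L^1_{\rm loc}$, we get $u_t\to0$ in $L^1(B(x,s))$. Thus $u_t(x)\to0$.

The section $\chi e-u_t$ is holomorphic on $\Omega$ and has locally finite $h$-norm. Let $e$ run through a basis and take $t$ large. We obtain a holomorphic $r\times r$ matrix $S$ on $\Omega$ with
$$\det S\not\equiv0,\qquad S^*hS\in L^1_{\rm loc}(\Omega).$$

### Step 2. Griffiths semipositivity

Fix $\varepsilon>0$ and a point of $\Omega$ at distance more than $5\varepsilon$ from $\partial\Omega$. Choose any unitary coordinates $(\zeta,w)\in\mathbb C\times\mathbb C^{n-1}$ centred there. Let $D\Subset D'\subset\mathbb C$ and $B\Subset B'\subset\mathbb C^{n-1}$ be the centred discs and balls of radii $2\varepsilon$ and $3\varepsilon$. If $n=1$, omit $w$.

*Claim.* Let $\beta\in C_c^\infty(D,\mathbb C^r)$, $a\in\mathbb C$, $t>0$ and $\lambda=t|\zeta-a|^2$. Then for a.e. $b\in B$,
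$$t\int_D|\beta|^2_{g(\zeta,b)}e^{\lambda}\le\int_D|\partial_\zeta\beta|^2_{g(\zeta,b)}e^{\lambda}.\tag{3.1}$$

Let $f\in C_c^\infty(D,\mathbb C^r)$. Cutting off its Cauchy transform gives $F\in C_c^\infty(D',\mathbb C^r)$ with $\partial_{\bar\zeta}F=f$ near $\overline D$. Take $\sigma\in C_c^\infty(B')$ equal to $1$ on $B$. Take a smooth convex function $\tau(\zeta)$ that vanishes on $\overline D$ and is positive elsewhere. Apply (H) to
$$\alpha=\bar\partial\big(\sigma(w)SF(\zeta)\big),\qquad\psi=\lambda+k\tau+T|w-b|^2,\qquad k\in\mathbb N,\ T>0.$$
Let $d\nu=(T/\pi)^{n-1}e^{-T|w-b|^2}dV$ on $D'\times B'$. Integration by parts in $\zeta$ gives $\int\sigma\beta^*Sf\,d\nu=-\int(\partial_\zeta\beta)^*u\,d\nu$. Therefore
$$\Big|\int\sigma\beta^*Sf\,d\nu\Big|^2\le\int|\partial_\zeta\beta|_g^2e^\lambda d\nu\cdot\int\Big(\frac{|\sigma S\partial_{\bar\zeta}F|_h^2}{t}+\frac{|\bar\partial\sigma|^2|SF|_h^2}{T}\Big)e^{-\lambda-k\tau}d\nu .$$
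The integrals in $\zeta$ are integrable functions of $w$. Let $b\in B$ be a Lebesgue point of all of them, for every $k$. Let $T\to\infty$ and then $k\to\infty$. On the slice $w=b$ we obtain
$$\Big|\int_D\beta^*Sf\Big|^2\le\frac1t\int_D|\partial_\zeta\beta|^2_ge^\lambda\cdot\int_D|Sf|^2_he^{-\lambda}.\tag{3.2}$$

For a.e. $b$, this holds for all $f$ in a countable set that is uniformly dense in $C_c(D,\mathbb C^r)$. Also, for a.e. $b$, the matrices $g$ and $S^*hS$ are integrable on the slice, and $S$ and $h$ are invertible a.e. on it. The sections $Sf$ are then dense in $L^2(D,he^{-\lambda})$. So in (3.2) we may replace $Sf$ by $e^\lambda g\beta$, which belongs to this space. This proves (3.1).

Inequality (3.1) is linear in $g$, and we may translate $\beta$ and $a$. By Fubini's theorem it therefore holds with $g(\cdot,b)$ replaced by $P=g_\varepsilon(\cdot,0)$, for all $\beta$ supported in $|\zeta|<\varepsilon$. Take $a=0$ and $\beta=\chi e^{-\lambda}P^{-1}e_1$. Lemma 3.1 in dimension one gives $tI_t\le tI_t+\mathcal N+o(1)$, so $\mathcal N\ge0$.

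The point, the direction and $e_1$ were arbitrary. Hence $R(g_\varepsilon)\ge_G0$ at distance more than $5\varepsilon$ from $\partial\Omega$. It follows that $e^*ge$ is psh as a distribution for every $e\in\mathbb C^r$. So $g_\varepsilon$ decreases to a representative of $g$. For this representative, $\xi g\xi^*$ is a decreasing limit of psh functions by (2.2). Thus $h$ is Griffiths semipositive.

### Step 3. Nakano semipositivity almost everywhere

Let $x$ be a point where (2.4) holds. Assume $x=0$ and write $P=P^x$. Fix a small ball $B_0\Subset\Omega$ about $0$ such that $P>0$ on $\overline{B_0}$ and $h$ is integrable on $B_0$. Put
$$\Delta=|g-P|+|h-P^{-1}|.$$
We have $h-P^{-1}=h(P-g)P^{-1}$. So (2.4), Lemma 2.3 and Hölder's inequality give $\int_{B(0,s)}\Delta=o(s^{2n+2})$. Summing over dyadic shells,
$$\int_{B_0}(1+t|z|^2)\,\Delta\,d\gamma_t=o(1/t).\tag{3.3}$$

Use the notation of Lemma 3.1 on $B_0$. Choose $\chi'\in C_c^\infty(B_0)$ equal to $1$ near $\operatorname{supp}\chi$. Apply (H) to $\alpha=\bar\partial(\chi'\sum\bar z_je_j)$ and $\psi=t|z|^2$. On $\operatorname{supp}\chi$ the solution satisfies $\partial_{\bar j}u=e_j$, so
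$$\int\chi\sum_j|e_j|^2_{P^{-1}}\,d\gamma_t=-\int d_t^*u\,d\gamma_t .$$
The left side differs from $I_t$ by an exponentially small amount. Therefore
$$I_t^2+o(1/t)\le\frac1t\int|d_t|_g^2\,d\gamma_t\cdot\int|\alpha|_h^2\,d\gamma_t,$$
where $|\alpha|_h^2$ is the sum of the squared $h$-norms of the coefficients.

Now $|d_t|^2\le Ct(1+t|z|^2)$ for $t\ge1$, and $\alpha$ is bounded. By (3.3) and Lemma 3.1,
$$\int|d_t|^2_g\,d\gamma_t=tI_t+\mathcal N+o(1),\qquad\int|\alpha|_h^2\,d\gamma_t=I_t+o(1/t).$$
Hence $0\le\mathcal NI_t+o(1)$. Unless all $e_j$ vanish, $I_t$ has a positive limit. So $\mathcal N\ge0$, which proves Theorem A. $\square$

## 4. Nakano positive smoothing outside a small set

**Proposition 4.1.** *Let $h$ satisfy (N) near a closed ball $\overline U$, and let $0<\eta<1$. There are $\varepsilon\in(0,\eta)$ and smooth real functions $\tilde w,v$ on $\overline U$ such that:*

1. *$|\tilde w|\le\eta$;*
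2. *$v$ is psh, $-1\le v\le0$, and $\int_U|v|\le\eta$;*
3. *the smooth metric $\tilde h=e^{-\tilde w}g_\varepsilon^{-1}$ is Nakano positive on $\{v\ge-1/2\}$.*

*If $h$ is continuous and positive definite, one can take $v=0$.*

*Proof.* Take balls $U\Subset U'\Subset U''$ with (N) holding near $\overline{U''}$. After scaling $h$ we may assume $g\le I$ on $U''$, so that $\phi\le0$.

**Choice of parameters.** We make the following choices in order.

* Choose $K>0$ with $\int_{U''}|\phi|\le K\eta/2$. Let $\Phi$ be as in Lemma 2.2, and choose $M$ with $-M\le\Phi\le0$.
* Choose $\delta\in(0,1)$, and then $c\in(0,1)$, so that
$$\delta(M+M^2)+(2M+\delta^{-1})c<\eta/4.\tag{4.1}$$
* Choose $O$ and $p$ by Lemma 2.5 with $\int_{U''}|p|\le c\eta/2$.

Put
$$G=U'\setminus O,\qquad A=\{z\in\overline U:\ \phi(z)\ge-K,\ p(z)\ge-c\}.$$
The set $A$ is compact and contained in $G$. On $A$ we have $e^{-K}I\le g\le I$.

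**A small function that dominates the curvature on $O$.** The function
$$H(a,b)=\delta\Big(a-\frac b{2\delta}\Big)^2+\Big(M+\frac1{2\delta}\Big)b$$
is convex. It is nondecreasing in each variable on $[0,M]\times[-1,0]$. So $W=H(\Phi+M,p)$ is psh. On the open set $O$ it equals $\delta(\Phi+M)^2+\Phi$ plus a constant. Consequently
$$LW\ge\mathbf 1_O\,L\Phi,\qquad|W|\le\delta M^2+(2M+\delta^{-1})|p|.\tag{4.2}$$

Define
$$w=\ell^\varepsilon-(1-\delta)\Phi_\varepsilon+W_\varepsilon .$$
On $A$, both $\ell^\varepsilon$ and $\Phi_\varepsilon$ decrease to the continuous function $\phi|_A$. By Dini's theorem their difference tends to $0$ uniformly on $A$. Also $|p|_\varepsilon=-p_\varepsilon\le-p\le c$ on $A$. So (4.1) and (4.2) give
$$|w|<\eta/4\quad\text{on }A\tag{4.3}$$
for all small $\varepsilon$.

**Curvature on $A$.** Write $R(g_\varepsilon)=\mathcal R_\varepsilon+Y$. Then
$$Y_{j\bar k}(z)=\big((\Gamma_{j\bar k})_\varepsilon-(g_\varepsilon)_jg_\varepsilon^{-1}(g_\varepsilon)_{\bar k}\big)(z)=\int b_j(y)^*b_k(y)\,\rho_\varepsilon(z-y)\,dV(y),$$
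where
$$b_k(y)=g(y)^{-1/2}\big(g_{\bar k}(y)-g(y)\,g_\varepsilon(z)^{-1}(g_\varepsilon)_{\bar k}(z)\big).$$
The second equality follows by expanding the product. Thus $Y\ge_G0$. By Lemma 2.1, $\mathcal R_\varepsilon\ge_N0$. In view of (2.1) and (2.3), we have $R(e^wg_\varepsilon)\ge_N0$ at every point where
$$Lw\ge\operatorname{tr}(g_\varepsilon^{-1}Y)=L\ell^\varepsilon-\operatorname{tr}(g_\varepsilon^{-1}\mathcal R_\varepsilon).\tag{4.4}$$

We verify (4.4) on $A$. By Dini's theorem, $g_\varepsilon\to g$ uniformly on $A$. Also $g$ is uniformly continuous on the intersection of $G$ with a compact neighbourhood of $\overline U$ in $U'$. So if $\varepsilon$ is small, $z\in A$, $y\in G$ and $|y-z|\le\varepsilon$, then
$$\phi(y)>-K-1,\qquad g_\varepsilon(z)^{-1}\ge(1-\delta)g(y)^{-1}.$$
Using $\mathcal R\ge_G0$, then Lemma 2.2, and then (4.2), we get for $z\in A$
$$\begin{aligned}
\operatorname{tr}(g_\varepsilon^{-1}\mathcal R_\varepsilon)(z)&\ge(1-\delta)\int_G\rho_\varepsilon(z-y)\operatorname{tr}\big(g(y)^{-1}d\mathcal R(y)\big)\\
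&=(1-\delta)(\mathbf 1_GL\Phi)_\varepsilon(z)\\
&\ge(1-\delta)L\Phi_\varepsilon(z)-LW_\varepsilon(z).
\end{aligned}$$
This is (4.4). Fix $\varepsilon<\eta$ for which (4.3) and (4.4) hold on $A$.

**Conclusion.** Choose a smooth $T:\mathbb R\to[-\eta/2,\eta/2]$ with $T(s)=s$ for $|s|\le\eta/4$. Put $\tilde w=T(w)+\eta'|z|^2$, where $\eta'>0$ is so small that (1) holds. By (4.3) and (4.4), $\tilde h$ is Nakano positive at each point of $A$. It is therefore Nakano positive on a relatively open set $V\subset\overline U$ containing $A$.

The psh function
$$v^0=\max\{-1,\ \phi/K+p/c\}$$
equals $-1$ on $\overline U\setminus A$ and satisfies $\int_{U''}|v^0|\le\eta$. Its mollifications lie between $v^0$ and $0$. By Dini's theorem they tend to $-1$ uniformly on the compact set $\overline U\setminus V$. A sufficiently fine mollification $v$ therefore satisfies (2) and (3).

If $h$ is continuous and positive definite, take $K\ge\sup_{U''}|\phi|$, $O=\emptyset$ and $p=0$. Then $A=\overline U$, and $v=0$ works. $\square$

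## 5. The estimate on a ball

We use the following monotonicity property [D, VIII.6.3]. For an $(n,q)$-form $f$ and fixed $\theta>0$, the densities $|f|^2_\omega dV_\omega$ and $\langle B_\theta^{-1}f,f\rangle_\omega dV_\omega$ do not increase when $\omega$ increases. We write $(\cdot,\cdot)$ for $L^2$ inner products.

**Proposition 5.1.** *Let $h$ satisfy (N) near a closed ball $\overline U$. Let $\omega$ be a Kähler form and $\psi$ a smooth strictly psh function, both defined near $\overline U$. Let $q\ge1$, and let $f\in L^2_{n,q}(U;\omega,he^{-\psi})$ be $\bar\partial$-closed. Then there is $u$ with $\bar\partial u=f$ and*
$$\int_U|u|^2_{\omega,h}e^{-\psi}dV_\omega\le C_f:=\int_U\langle B_{i\partial\bar\partial\psi}^{-1}f,f\rangle_{\omega,h}\,e^{-\psi}dV_\omega .$$

*Proof.* Let $\eta\to0$ along a sequence, and take $\tilde h$ and $v$ from Proposition 4.1. Then $\tilde h\le e^\eta h$, and $\tilde h^{-1}\to g$ boundedly and pointwise. Fix a complete Kähler form $\hat\omega$ on $U$, and put
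$$a=\eta^{-1/(2n)},\qquad\omega_\eta=\omega+\eta\hat\omega+a\,i\partial\bar\partial e^v,\qquad J=\omega_\eta^n/\omega^n\ge1.$$
The Kähler form $\omega_\eta$ is complete. For compact $Z\subset U$ and $1\le k\le n$, the Chern–Levine–Nirenberg inequality [D, III.3.3] gives
$$\int_Z(i\partial\bar\partial e^v)^k\wedge\omega^{n-k}\le C\|e^v\|_\infty^{k-1}\|e^v-1\|_{L^1(U)}\le C\eta.$$
Since $a^n\eta\to0$, it follows that $J\to1$ in $L^1_{\rm loc}(U)$.

Fix a smooth $\chi_0:\mathbb R\to[0,1]$ that vanishes on $(-\infty,-1/2]$ and equals $1$ on $[-1/4,\infty)$. Put $\chi=\chi_0(v)$. Then $\chi\to1$ in measure on $U$. Since $\omega_\eta\ge ae^{-1}\,i\partial v\wedge\bar\partial v$, we have $|\bar\partial\chi|_{\omega_\eta}\le Ca^{-1/2}$.

Now form norms, adjoints and $B=B_{i\partial\bar\partial\psi}$ using $\omega_\eta$ and $\tilde he^{-\psi}$. Let $\alpha$ be a smooth compactly supported $(n,q)$-form. The metric $\tilde h$ is Nakano positive on the support of $\chi\alpha$. So the Bochner–Kodaira–Nakano inequality for $\chi\alpha$ gives
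$$(B\chi\alpha,\chi\alpha)^{1/2}\le\big(\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2\big)^{1/2}+Ca^{-1/2}\|\alpha\|.$$
By completeness [D, VIII.3.2], this extends to $\operatorname{Dom}\bar\partial\cap\operatorname{Dom}\bar\partial^*$.

Monotonicity and $\tilde h\le e^\eta h$ give
$$(B^{-1}f,f)\le e^\eta C_f,\qquad\|(1-\chi)f\|^2\le e^\eta\int_U(1-\chi)^2|f|^2_{\omega,h}e^{-\psi}dV_\omega\to0.$$
Let $\alpha\in\operatorname{Dom}\bar\partial^*$, and let $\alpha'$ be its orthogonal projection to $\ker\bar\partial$. Then $\bar\partial^*\alpha'=\bar\partial^*\alpha$, and
$$|(f,\alpha)|\le|(f,\chi\alpha')|+|((1-\chi)f,\alpha')|\le(e^\eta C_f)^{1/2}\|\bar\partial^*\alpha\|+o(1)\|\alpha\|,$$
with $o(1)$ independent of $\alpha$. By the Hahn–Banach theorem,
$$f=\bar\partial u_\eta+r_\eta,\qquad\|u_\eta\|^2\le e^\eta C_f,\qquad\|r_\eta\|\to0.$$

All eigenvalues of $\omega_\eta$ with respect to $\omega$ are at least $1$, and their product is $J$. So every $(n,k)$-form $\beta$ satisfies
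$$J^{-1}|\beta|^2_\omega\,dV_\omega\le|\beta|^2_{\omega_\eta}\,dV_{\omega_\eta}.$$
Thus $y_\eta=J^{-1/2}\tilde h^{1/2}u_\eta$ has squared norm at most $e^\eta C_f$ in the fixed space $L^2(U;\omega,e^{-\psi}I)$. Pass to a subsequence with weak limit $y$.

Since $J^{1/2}\tilde h^{-1/2}\to g^{1/2}$ strongly in $L^2_{\rm loc}$, we get $u_\eta\to u:=g^{1/2}y$ as distributions. The same argument gives $r_\eta\to0$ as distributions. Hence $\bar\partial u=f$. The norm of $u$ with respect to $he^{-\psi}$ equals the norm of $y$, whose square is at most $C_f$. $\square$

## 6. Proof of Theorem B

In this section norms and adjoints refer to $\omega$ and the singular metric $h$ itself. Since $g$ is locally bounded, $L^2(h)$ embeds continuously in $L^2_{\rm loc}$, so the maximal operator $\bar\partial$ is closed. It is densely defined by Lemma 2.3. Let $\bar\partial^*$ be its Hilbert space adjoint.

For a smooth real function $\tau$, let $\iota_\tau$ be the pointwise adjoint of $\bar\partial\tau\wedge\cdot$. If $\tau$ and $d\tau$ are bounded, the Leibniz rule for $\bar\partial$ shows that multiplication by $\tau$ preserves $\operatorname{Dom}\bar\partial^*$, and
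$$\bar\partial^*(\tau\alpha)=\tau\bar\partial^*\alpha-\iota_\tau\alpha.\tag{6.1}$$

**Proposition 6.1.** *Under the hypotheses of Theorem B, every compactly supported $(n,q)$-form $\alpha\in\operatorname{Dom}\bar\partial\cap\operatorname{Dom}\bar\partial^*$ satisfies*
$$(B_\theta\alpha,\alpha)\le\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2.$$

*Proof.* Define a functional, linear in the smooth real function $\tau$, by
$$\mathcal E_\alpha(\tau)=\int\Big[\tau\big(|\bar\partial\alpha|^2+|\bar\partial^*\alpha|^2\big)-2\operatorname{Re}\langle\bar\partial^*\alpha,\iota_\tau\alpha\rangle+\langle B_{i\partial\bar\partial\tau}\alpha,\alpha\rangle\Big]dV_\omega .$$
Fix $\eta>0$. Every point has a small coordinate ball $U$ such that, near $\overline U$, the bundle is trivial, $\omega=i\partial\bar\partial\Psi$, and some real quadratic polynomial $\lambda$ satisfies $\theta-\eta\omega\le i\partial\bar\partial\lambda\le\theta$. We shall prove, for sufficiently small such $U$, that
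$$\mathcal E_\alpha(\tau)\ge\int\tau\langle B_{i\partial\bar\partial\lambda}\alpha,\alpha\rangle\,dV_\omega\qquad\text{for }0\le\tau\in C_c^\infty(U).\tag{6.2}$$
Summing over a partition of unity near $\operatorname{supp}\alpha$ then gives
$$\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2\ge(B_\theta\alpha,\alpha)-q\eta\|\alpha\|^2,$$
and letting $\eta\to0$ finishes the proof.

To prove (6.2), we may multiply $\alpha$ by a cutoff equal to $1$ near $\operatorname{supp}\tau$. So assume $\operatorname{supp}\alpha\Subset U$. By adding small constants to $\tau$, it then suffices to treat functions $\tau$ that are smooth and strictly positive near $\overline U$.

**Step 1. Weights of large curvature.** Let $\psi$ be smooth near $\overline U$, with $|i\partial\bar\partial\psi-t\omega|_\omega\le C_0$ on $\overline U$. We claim that for $t\ge t_0$,
$$\mathcal E_\alpha(e^{-\psi})\ge\int e^{-\psi}\Big\langle\Big(B_{i\partial\bar\partial\lambda}-\frac{C}{t}\Big)\alpha,\alpha\Big\rangle dV_\omega,\tag{6.3}$$
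where $t_0$ and $C$ depend on $\psi$ only through $C_0$.

Use a subscript $\psi$ for the space $L^2(U;\omega,he^{-\psi})$. By (6.1), $\bar\partial^*_\psi\alpha=\bar\partial^*\alpha+\iota_\psi\alpha$. On $(n,q)$-forms we have $\langle B_{i\partial\psi\wedge\bar\partial\psi}\alpha,\alpha\rangle=|\iota_\psi\alpha|^2$. Therefore
$$\mathcal E_\alpha(e^{-\psi})=\|\bar\partial\alpha\|_\psi^2+\|\bar\partial_\psi^*\alpha\|_\psi^2-(B_{i\partial\bar\partial\psi}\alpha,\alpha)_\psi.\tag{6.4}$$

By Lemma 2.4(a), $he^\lambda$ satisfies (N). For large $t$, Proposition 5.1 applies to it with the weight $\lambda+\psi$. On $(n,q)$-forms write
$$B=B_{i\partial\bar\partial(\lambda+\psi)}=qt+B',\qquad\|B'\|\le C.$$
Decompose $\alpha=\alpha'+\alpha''$ in the weighted space, with $\alpha'\in\ker\bar\partial$ and $\alpha''\perp\ker\bar\partial$.

Solve $\bar\partial u=\alpha'$ by Proposition 5.1. Then
$$\|\alpha'\|_\psi^4=|(u,\bar\partial^*_\psi\alpha)_\psi|^2\le(B^{-1}\alpha',\alpha')_\psi\,\|\bar\partial^*_\psi\alpha\|_\psi^2.$$
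Since $B^{-1}=(qt)^{-1}-(qt)^{-2}B'+O(t^{-3})$, this yields
$$\|\bar\partial^*_\psi\alpha\|^2_\psi\ge(B\alpha',\alpha')_\psi-\frac Ct\|\alpha'\|^2_\psi.$$

The form $\alpha''$ is the minimal solution of $\bar\partial\alpha''=\bar\partial\alpha$. Proposition 5.1 in degree $q+1$ gives
$$\|\bar\partial\alpha\|_\psi^2\ge\big((q+1)t-C\big)\|\alpha''\|_\psi^2\ge(B\alpha'',\alpha'')_\psi+\frac t2\|\alpha''\|_\psi^2$$
for large $t$. If $q=n$, then $\alpha''=0$ and this is trivial. Finally, by orthogonality,
$$2|(B\alpha',\alpha'')_\psi|=2|(B'\alpha',\alpha'')_\psi|\le\frac t2\|\alpha''\|_\psi^2+\frac Ct\|\alpha'\|_\psi^2.$$
Combining the last three inequalities,
$$\|\bar\partial\alpha\|_\psi^2+\|\bar\partial^*_\psi\alpha\|_\psi^2\ge(B\alpha,\alpha)_\psi-\frac Ct\|\alpha\|_\psi^2.$$
With (6.4), this proves (6.3).

**Step 2. Every positive $\tau$ is a superposition of such weights.** Put
$$\mathcal D(z,a)=\Psi(z)-\Psi(a)-2\operatorname{Re}\Big(\sum_j\Psi_j(a)(z_j-a_j)+\frac12\sum_{j,k}\Psi_{jk}(a)(z_j-a_j)(z_k-a_k)\Big).$$
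Then $i\partial\bar\partial_z\mathcal D=\omega$. If $U$ is small enough, Taylor's formula gives $c|z-a|^2\le\mathcal D(z,a)\le C|z-a|^2$ for $z,a$ in a slightly larger ball $U'$. Take $0\le\sigma\in C_c^\infty(U')$ equal to $1$ near $\overline U$, and set
$$Z_t(z)=t^n\int e^{-t\mathcal D(z,a)}\sigma(a)\,dV(a)=\int e^{-t\mathcal D(z,z+y/\sqrt t)}\,\sigma(z+y/\sqrt t)\,dV(y).$$
The function $\mathcal D(z,z+b)$ and its derivatives in $z,\bar z$ at fixed $b$ are $O(|b|^2)$. So the derivatives of order at most two of the last integrand are bounded by $C(1+|y|^4)e^{-c|y|^2}$. Hence, uniformly for large $t$, the function $Z_t$ is bounded in $C^2(\overline U)$. It is also bounded below by a positive constant.

Define $\psi^a$ by
$$e^{-\psi^a}=\tau\,t^ne^{-t\mathcal D(\cdot,a)}/Z_t.$$
Then $i\partial\bar\partial\psi^a-t\omega=i\partial\bar\partial\log(Z_t/\tau)$ is bounded independently of $a$ and $t$. Moreover
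$$\int e^{-\psi^a}\sigma(a)\,dV(a)=\tau.$$
Integrate (6.3) for $\psi^a$ against $\sigma(a)\,dV(a)$, use the linearity of $\mathcal E_\alpha$, and let $t\to\infty$. This gives (6.2). $\square$

*End of the proof of Theorem B.* Suppose first that $\omega$ is complete. Take compactly supported cutoffs $\tau_\nu\uparrow1$ with $\sup|d\tau_\nu|\to0$. By (6.1) and monotone convergence, Proposition 6.1 extends to all of $\operatorname{Dom}\bar\partial\cap\operatorname{Dom}\bar\partial^*$. Projecting to $\ker\bar\partial$ as in §5, we obtain
$$|(f,\alpha)|^2\le\Big(\int_X\langle B_\theta^{-1}f,f\rangle\, dV_\omega\Big)\|\bar\partial^*\alpha\|^2\qquad\text{for all }\alpha\in\operatorname{Dom}\bar\partial^*.$$
The Hahn–Banach theorem gives $u$.

In general, let $\hat\omega$ be a complete Kähler form, and apply the complete case to $\omega_\nu=\omega+\hat\omega/\nu$. By monotonicity, the solutions $u_\nu$ satisfy
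$$\int_X|u_\nu|^2_{\omega_k,h}\,dV_{\omega_k}\le\int_X\langle B_\theta^{-1}f,f\rangle_{\omega,h}\,dV_\omega\qquad(\nu\ge k).$$
A diagonal subsequence converges weakly in each of these spaces to a solution $u$. Letting $k\to\infty$ gives the estimate by monotone convergence. $\square$

## 7. Proofs of Corollary C and Theorem D

*Proof of Corollary C.* The parenthetical assertion follows from the local boundedness of $g$ and Lemma 2.3.

Assume (1). By Lemma 2.4(a) with $\lambda=-\psi$, the metric $he^{-\psi}$ is Griffiths semipositive. Its curvature is a.e. at least $i\partial\bar\partial\psi\otimes\mathrm{Id}$ in the sense of Nakano. Stein manifolds carry complete Kähler metrics, so Theorem B gives (4).

Statement (4) with $q=1$ on a coordinate ball gives (2). Indeed, we may identify $(0,1)$-forms with $(n,1)$-forms by multiplying with $dz_1\wedge\dots\wedge dz_n$, and a section $u$ is smooth whenever $\bar\partial u$ is smooth. Theorem A gives (2)$\Rightarrow$(1).

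By Lemma 2.4(b), condition (N) is preserved by tensor products. Applying (1)$\Rightarrow$(4) to each $h^{\otimes m}$ on a fixed coordinate ball gives (1)$\Rightarrow$(3). Finally, (3)$\Rightarrow$(2) is trivial. $\square$

*Proof of Theorem D.* Let $h$ be continuous and positive definite, and assume (N). On a closed coordinate ball, Proposition 4.1 with $v=0$ gives smooth Nakano positive metrics $\tilde h_\nu$ with
$$e^{-4^{-\nu}}h\le\tilde h_\nu\le e^{4^{-\nu}}h.$$
The metrics $e^{-2\cdot4^{-\nu}}\tilde h_\nu$ increase uniformly to $h$.

Conversely, smooth Nakano positive metrics satisfy (H) on a ball. The estimate passes to a uniform limit by taking weak limits of the solutions. $\square$

For discontinuous metrics we obtain smooth Nakano positive approximations only outside the small sets of Proposition 4.1. We do not know whether these sets can be removed. Theorems A and B do not require it.
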